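\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ECH}{ECH}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[The Symmetric Viterbo Conjecture In Dimension Four]{The Symmetric Viterbo Conjecture In Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

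\begin{abstract}
We prove that the Ekeland--Hofer--Zehnder capacity $c(X)$ and the volume of any centrally symmetric convex body $X$ in $\R^4$ satisfy Viterbo's inequality
\[c(X)^2 \le 2\cdot\vol(X).\]
The proof combines a systolic estimate for symmetric, dynamically convex domains, obtained from embedded contact homology, with a new property of convex domains: their symmetric closed orbits of rotation number less than two are unknotted. We also show that the inequality fails for symmetric domains that are only dynamically convex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{v2000}, Viterbo proposed an isoperimetric inequality for Hamiltonian dynamics. Let $X\subset\R^{2n}$ be a convex body with Euclidean volume $\vol(X)$, and let $c(X)$ be the least action of a closed characteristic on its boundary. In its systolic form, the conjecture asserts that
\begin{equation}\label{eq:viterbo}
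c(X)^n \le n!\cdot\vol(X).
\end{equation}
This inequality holds up to a factor exponential in $n$ \cite{amo2008}. It holds as stated near the ball \cite{abhs1,ab2023,e2024} and for monotone toric domains \cite{ghr2022}.

The conjecture has also served as a test of what convexity means symplectically. Abbondandolo--Bramham--Hryniewicz--Salom\~ao \cite{abhs2} found dynamically convex domains in $\R^4$ that violate \eqref{eq:viterbo}. Chaidez--Edtmair \cite{ce1,ce2} then used the Ruelle invariant to separate convexity from dynamical convexity in every dimension, and they asked for a description of convexity by intrinsic properties. Finally, Haim-Kislev--Ostrover \cite{hko2024} showed that \eqref{eq:viterbo} fails even for convex bodies. Their example in $\R^4$ is a product of two pentagons, and it is not centrally symmetric.

In this paper, we prove \eqref{eq:viterbo} for all centrally symmetric convex bodies in $\R^4$. Along the way we isolate the intrinsic property of convex domains that is responsible for it. This property concerns the knot types of closed orbits, and dynamically convex domains need not have it.

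\subsection{Central Symmetry}\label{subsec:symmetry}
We call $X$ \emph{symmetric} if $X=-X$. The symmetric case of \eqref{eq:viterbo} has attracted particular attention because it implies the symmetric Mahler conjecture, by work of Artstein-Avidan--Karasev--Ostrover \cite{ako2014}. If $\partial X$ is not smooth, then $c(X)$ denotes the Ekeland--Hofer--Zehnder capacity, which is the continuous extension of the least action to all convex bodies. Our main result is the following.

\begin{thm}\label{thm:main}
Every symmetric convex body $X\subset\R^4$ satisfies
\[c(X)^2\le 2\cdot\vol(X).\]
If $\partial X$ is smooth and positively curved, then equality holds if and only if $X$ is symplectomorphic to a ball.
\end{thm}

Symmetrization gives an estimate for bodies with no symmetry.

\begin{cor}\label{cor:general}
Every convex body $X\subset\R^4$ satisfies $c(X)^2\le\frac{35}{8}\cdot 2\vol(X)$.
\end{cor}

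\begin{remark}
For recent work on the Viterbo conjecture in the presence of symmetry, see Chaidez--Tanny \cite{ct2026} for finite groups and Melo--Ramos--Vicente \cite{mrv2026} for the circle. For Lagrangian products in $\R^4$, see Balitskiy--Mitrofanov--Polyanskii \cite{bmp2026}. Our argument is specific to dimension four. It also leaves open whether the Gromov width of a symmetric convex body in $\R^4$ equals $c(X)$.
\end{remark}

\subsection{Convexity And Knots}\label{subsec:knots}
Let $X\subset\C^2$ be a star-shaped domain with smooth boundary. The standard Liouville form restricts to a contact form on $\partial X$, and the closed characteristics are the closed orbits of its Reeb flow. Such an orbit $\gamma$ has a period, or action, $\A(\gamma)$ and a \emph{rotation number} $\rho(\gamma)$ (see \S\ref{subsec:rotation}). The latter is the integral of the Ruelle density of \cite{ce2} over the orbit. A simple orbit is a transverse knot, so it also has a self-linking number $\slk(\gamma)$, which is an odd integer. We continue to write $c(X)$ for the least period.

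\begin{definition}
The domain $X$ is \emph{dynamically convex} if $\rho(\gamma)>1$ for every closed orbit $\gamma$. If $X$ is symmetric, then a \emph{symmetric orbit} is a simple closed orbit $\gamma$ with $-\gamma=\gamma$.
\end{definition}

The condition $\rho>1$ is equivalent to the usual lower bound of $3$ on the Conley--Zehnder index. Convex domains with positively curved boundary satisfy it by Hofer--Wysocki--Zehnder \cite{hwz1998}. We show that they obey a further, topological restriction.

\begin{thm}\label{thm:unknot}
Let $X\subset\C^2$ be a symmetric convex domain with smooth, positively curved boundary. Then every symmetric orbit $\gamma$ with $\rho(\gamma)<2$ is unknotted.
\end{thm}

Hainz--Hamenst\"adt \cite{hh2011} proved that orbits of index three have self-linking number $-1$ under a curvature pinching hypothesis, and Abbondandolo--Edtmair--Kang \cite{aek2024} proved that orbits of least action on a convex boundary are unknotted. Theorem \ref{thm:unknot} requires neither pinching nor minimality. As in Milnor's proof of the F\'ary--Milnor theorem \cite{m1950}, we find a linear function with a single local maximum on the knot.

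\subsection{Dynamical Convexity}\label{subsec:dynconvex}
The other half of the proof of Theorem \ref{thm:main} makes no use of convexity. It is a systolic inequality in which each orbit is weighted by its self-linking number.

\begin{thm}\label{thm:weighted}
Let $X\subset\C^2$ be a symmetric, dynamically convex domain whose closed orbits are all non-degenerate. Let $\mathcal P$ be the set of symmetric orbits with $\rho(\gamma)<2$ and $\slk(\gamma)\ge-1$. Then $\mathcal P$ is non-empty and
\[\inf_{\gamma\in\mathcal P}\ \frac{\A(\gamma)^2}{\slk(\gamma)+2}\ \le\ 2\cdot\vol(X).\]
\end{thm}

An unknot has $\slk\le-1$ by Bennequin's inequality \cite{b1983}. So in the convex case, every denominator is $1$ by Theorem \ref{thm:unknot}, and Theorem \ref{thm:main} follows.

\vspace{3pt}

\emph{Proof Sketch.} We work on the quotient $\partial X/\pm1\simeq\R P^3$ and consider the cobordism from it to the quotient of a small, nearly round ellipsoid. For even $d$, the $d$-th power of the short orbit of the ellipsoid represents a class $\sigma_d$ of degree $d^2/2$ in embedded contact homology (ECH). The cobordism map produces a holomorphic current with $d$ or more negative ends, counted with multiplicity, whose action is at most the spectral invariant of $\sigma_d$.

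The degree $d^2/2$ is exactly what these negative ends contribute to the adjunction formula. This is where the symmetry is used. Nothing is left over for the positive ends, so one expects each component to have a single positive end, of the lowest possible index. The obstacle is that multiple covers of these same components can have negative ECH index. We remove it by a $C^0$-small change of the contact form that raises the rotation numbers of the relevant orbits almost to the next integer. A component ending at the image of $\gamma\in\mathcal P$ then accounts for at most $\sqrt{\slk(\gamma)+2}$ negative ends. This bounds the spectral invariant from below, and the ECH volume formula finishes the proof. \qed

\begin{remark}
Hutchings \cite{h2016b} used the volume formula to bound the mean action of periodic orbits of disk maps. The fact that elliptic orbits with nearly integral rotation number control the index of multiple covers is also due to him, and underlies the tame cobordisms of \cite{h2016a}.
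\end{remark}

The denominator in Theorem \ref{thm:weighted} cannot be dropped. Adapting the construction of \cite{abhs2}, we prove the following.

\begin{prop}\label{prop:example}
For every $\epsilon>0$, there is a symmetric, dynamically convex domain $X\subset\C^2$ with
\[c(X)^2\ge\Big(\frac98-\epsilon\Big)\cdot2\vol(X).\]
\end{prop}

Thus, among symmetric domains, Viterbo's inequality distinguishes convexity from dynamical convexity.

\subsection*{Outline}
In {\bf \S\ref{sec:convex}}, we review rotation numbers (\S\ref{subsec:rotation}) and prove Theorem \ref{thm:unknot} (\S\ref{subsec:unknot}).

In {\bf \S\ref{sec:ech}}, we state the facts that we need about the ECH index (\S\ref{subsec:index}), spectral invariants (\S\ref{subsec:spectral}) and holomorphic currents (\S\ref{subsec:currents}). We then treat nearly round ellipsoids (\S\ref{subsec:ellipsoids}).

In {\bf \S\ref{sec:bound}}, we modify the contact form (\S\ref{subsec:twist}), estimate the index of multiple covers (\S\ref{subsec:excess}) and prove Theorem \ref{thm:weighted} (\S\ref{subsec:weighted}).

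In {\bf \S\ref{sec:final}}, we deduce Theorem \ref{thm:main} and Corollary \ref{cor:general} (\S\ref{subsec:mainproof}), and we construct the domains of Proposition \ref{prop:example} (\S\ref{subsec:example}).

\section{Symmetric Orbits On Convex Boundaries}\label{sec:convex}

In this section, we prove Theorem \ref{thm:unknot}. The only input is the positivity of the linearized flow.

\subsection{Rotation Numbers}\label{subsec:rotation}
Let $\omega$ be the standard symplectic form on $\C^2$, let $J$ be multiplication by $i$, and let $\lambda_0=\frac12\sum_j(x_jdy_j-y_jdx_j)$. If $X$ is star-shaped, then radial projection identifies $\ker(\lambda_0|_{\partial X})$ with the standard contact structure $\xi$ on $S^3$. We fix the trivialization $\tau$ of $\xi$ given by the vector fields
\[(\bar z_2,-\bar z_1)\qquad\text{and}\qquad i\cdot(\bar z_2,-\bar z_1).\]
The self-linking number of a simple orbit is its linking number with its push-off along $\tau$.

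Let $\gamma$ be a closed orbit of period $T$, and transport a non-zero vector of $\xi$ along $\gamma$ by the linearized flow. If $2\pi\theta(t)$ is a continuous choice of its argument with respect to $\tau$, then
\[\rho(\gamma):=\lim_{N\to\infty}\frac{\theta(NT)}{N}.\]
This number varies continuously with the orbit and the contact form in the $C^\infty$ topology, and $\rho(\gamma^k)=k\rho(\gamma)$. The Conley--Zehnder index of a non-degenerate orbit is
\begin{equation}\label{eq:cz}
\CZ(\gamma)=\lfloor\rho(\gamma)\rfloor+\lceil\rho(\gamma)\rceil.
\end{equation}
A non-degenerate orbit is elliptic if $2\rho\notin\Z$, and it is hyperbolic if $\rho\in\Z$. The rotation number of a hyperbolic orbit is unchanged by small perturbations.

\subsection{Proof Of Unknottedness}\label{subsec:unknot}
Let $X$ be as in Theorem \ref{thm:unknot}, and let $H$ be the function that is homogeneous of degree two and equal to $1$ on $\partial X$. Then $H$ is even, $\nabla^2H$ is positive definite, and the Reeb vector field is $R=J\nabla H$. The antipodal map commutes with the flow and has no fixed points. So a symmetric orbit $\gamma$ of period $T$ satisfies
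\begin{equation}\label{eq:antiperiodic}
\gamma(t+T/2)=-\gamma(t).
\end{equation}

\begin{lemma}\label{lem:velocity}
If $\gamma$ is a symmetric orbit with $\rho(\gamma)<2$, then
\[\omega(\dot\gamma(0),\dot\gamma(t))\ne0\qquad\text{for}\qquad0<t<T/2.\]
\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the linearized flow of $H$ along $\gamma$, so that $\dot\Phi=J\,\nabla^2H(\gamma(t))\,\Phi$. It preserves $R$ and $\xi$. Choose a non-zero $v\in\xi_{\gamma(0)}$ and consider the path of Lagrangian planes
\[\Lambda(t):=\Phi(t)\cdot\operatorname{span}(\dot\gamma(0),v)=\operatorname{span}(\dot\gamma(t),\Phi(t)v).\]
Let $L$ be any fixed Lagrangian plane and let $\mu_N$ be the Maslov index of $\Lambda|_{[0,NT]}$ relative to $L$, as in \cite{rs1993}. We compute $\mu_N$ in two ways.

First, the Liouville vector field, $R$ and $\tau$ determine a symplectic frame of $\C^2$ at every point of $\partial X$. Since $\partial X$ is simply connected, the resulting loop of frames along $\gamma$ is contractible. Passing to this frame therefore changes $\mu_N$ by a bounded amount. In this frame, $\Lambda(t)$ is the sum of a constant line and a line that makes $\rho(\gamma)$ full turns per period on average. Hence
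\[\mu_N=2N\rho(\gamma)+O(1).\]
Second, the crossing form at a time when $\Lambda(t)\cap L\ne0$ is the restriction of $\nabla^2H$ to this intersection. It is positive definite, so $\mu_N$ is at least the number of such times in $(0,NT)$.

Now suppose that $\omega(\dot\gamma(0),\dot\gamma(t_0))=0$ with $0<t_0<T/2$. Then we can choose $L$ to contain both $\dot\gamma(0)$ and $\dot\gamma(t_0)$. By \eqref{eq:antiperiodic},
\[\dot\gamma(t)\in\Lambda(t)\cap L\qquad\text{whenever}\qquad t\equiv0\ \text{ or }\ t\equiv t_0\pmod{T/2}.\]
This gives four crossings per period. So $\mu_N\ge4N-1$, and therefore $\rho(\gamma)\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unknot}]
Consider the linear function $\ell=\omega(\dot\gamma(0),\cdot)$. By Lemma \ref{lem:velocity} and \eqref{eq:antiperiodic}, the only critical points of $\ell\circ\gamma$ are $0$ and $T/2$. They are non-degenerate, since
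\[\omega(\dot\gamma,\ddot\gamma)=\langle\dot\gamma,\nabla^2H\,\dot\gamma\rangle>0.\]
So every linear function $\ell'$ near $\ell$ has exactly two critical points on $\gamma$. It also has exactly two critical points on $\partial X$, and its other level sets in $\partial X$ are $2$-spheres. The Gauss map of $\partial X$ is a diffeomorphism, so we may choose $\ell'$ such that its critical points on $\partial X$ are not on $\gamma$. Then $\gamma$ is in one-bridge position with respect to $\ell'$, and thus it is unknotted.
\end{proof}

\section{Embedded Contact Homology}\label{sec:ech}

In this section, we state the results on ECH that we will use. A general reference is \cite{h2014}.

Throughout, $Y=S^3/\pm1$. Both $\xi$ and $\tau$ descend to $Y$, so closed orbits in $Y$ have rotation numbers and \eqref{eq:cz} holds. All contact forms in this section are non-degenerate and define the co-oriented contact structure $\xi$. A symmetric star-shaped domain $X$ determines a contact form $\lambda$ on $Y$, and by Stokes' theorem
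\begin{equation}\label{eq:volume}
\int_Y\lambda\wedge d\lambda=\frac12\int_X\omega^2=\vol(X).
\end{equation}
The preimage $\tilde\gamma$ of a simple, non-contractible orbit $\gamma$ in $Y$ is a symmetric orbit, with twice the action and twice the rotation number of $\gamma$.

\subsection{The ECH Index}\label{subsec:index}
An \emph{orbit set} is a formal product $\alpha=\prod_i\gamma_i^{n_i}$ of distinct simple orbits with positive multiplicities. Its action is $\A(\alpha)=\sum_in_i\A(\gamma_i)$. Let $\lk(\gamma_i,\gamma_j)$ denote the rational linking number in $Y$, which is half of the linking number of the preimages in $S^3$. For $i=j$, we use the push-off along $\tau$. We define
\[Q(\alpha):=\sum_{i,j}n_in_j\lk(\gamma_i,\gamma_j)\qquad\text{and}\qquad I(\alpha):=Q(\alpha)+\sum_i\sum_{k=1}^{n_i}\CZ(\gamma_i^k).\]
In particular, a simple, non-contractible orbit $\gamma$ has
\begin{equation}\label{eq:Qsl}
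Q(\gamma)=\tfrac12\slk(\tilde\gamma).
\end{equation}
Since $H_2(Y)=0$, there is a unique relative homology class between homologous orbit sets $\alpha$ and $\beta$. Its relative Chern class vanishes because $\tau$ is defined on all of $Y$, and its relative self-intersection number is $Q(\alpha)-Q(\beta)$. Its ECH index is therefore $I(\alpha)-I(\beta)$. The same holds in the product cobordisms below.

\subsection{Spectral Invariants}\label{subsec:spectral}
Let $\ECH_*(Y)$ denote embedded contact homology over $\Z/2$ in the zero class of $H_1(Y)$. Its chain complex is generated by the null-homologous orbit sets in which hyperbolic orbits have multiplicity one, and it is graded by $I$. The homology does not depend on the contact form. If $\sigma\ne0$ is a class, then $c_\sigma(\lambda)$ is the least $A$ such that $\sigma$ is represented by a sum of generators of action at most $A$.

\begin{thm}\label{thm:spectral}
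The spectral invariants have the following properties.
\begin{itemize}
\item[(a)] (Monotonicity, see \cite[\S2]{i2015}) If $\lambda'\le r\lambda$ for a constant $r>0$, then $c_\sigma(\lambda')\le r\cdot c_\sigma(\lambda)$.
\item[(b)] (Volume, \cite[Thm.~1.3]{cghr2015}) If $\sigma_k$ are non-zero homogeneous classes whose degrees $|\sigma_k|$ tend to infinity, then
\[\lim_{k\to\infty}\frac{c_{\sigma_k}(\lambda)^2}{|\sigma_k|}=\int_Y\lambda\wedge d\lambda.\]
\end{itemize}
\end{thm}

\subsection{Holomorphic Currents}\label{subsec:currents}
If $\lambda_-<\lambda_+$, then the region between these two forms in the symplectization of $Y$ is an exact cobordism $W$. We equip its completion with an admissible almost complex structure that is generic on both ends.

By a \emph{curve}, we mean an irreducible, somewhere injective holomorphic curve in the completion that is asymptotic to closed orbits. Every curve has a positive end, by Stokes' theorem. A \emph{current} is a finite sum $\cC=\sum_am_aC_a$ of distinct curves with positive integer multiplicities. It runs from the orbit set $\alpha$ formed by its positive ends to the orbit set $\beta$ formed by its negative ends. We have $\A(\beta)\le\A(\alpha)$, and we write $I(\cC)=I(\alpha)-I(\beta)$.

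\begin{lemma}[Existence]\label{lem:existence}
Suppose that the differential for $\lambda_-$ vanishes. Let $\beta_0$ be a generator for $\lambda_-$ and let $\sigma$ be its class. Then there is a current from an orbit set $\alpha$ to a null-homologous orbit set $\beta$ such that
\[\A(\alpha)\le c_\sigma(\lambda_+)\qquad\text{and}\qquad I(\alpha)\le I(\beta_0)\le I(\beta).\]
\end{lemma}

\begin{proof}
The cobordism map of $W$ is the canonical, grading preserving isomorphism between the homologies defined by $\lambda_+$ and $\lambda_-$. By \cite[Thm.~1.9]{ht2013}, it is induced below any action level by a chain map, each of whose non-zero coefficients is witnessed by a broken current. Apply this chain map to a homogeneous cycle that realizes $c_\sigma(\lambda_+)$. The image is $\beta_0$, since the differential for $\lambda_-$ vanishes. So there is a broken current from some generator $\alpha_0$ to $\beta_0$, where
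\[I(\alpha_0)=I(\beta_0)\qquad\text{and}\qquad\A(\alpha_0)\le c_\sigma(\lambda_+).\]
One level of it lies in the completion of $W$. The others lie in the symplectizations of the two ends. They do not increase the action, and they have non-negative ECH index by \cite[Prop.~3.7]{h2014}. So the level in $W$ has the stated properties.
\end{proof}

An end of a curve at the $q$-fold cover of a simple orbit $\gamma$ determines a braid $\zeta$ with $q$ strands around $\gamma$. We measure writhes $w(\zeta)$ and linking numbers $\ell(\zeta,\zeta')$ of such braids using $\tau$. The ends of a curve at covers of $\gamma$ form a braid $\bigcup_i\zeta_i$ with writhe
\[\sum_iw(\zeta_i)+\sum_{i\ne j}\ell(\zeta_i,\zeta_j).\]
We write $w_+$ and $w_-$ for the total writhes of the positive and negative ends, summed over all $\gamma$.

\begin{thm}[{\cite[\S4 and Thm.~5.1]{h2009}, see also \cite[\S3.3 and \S5.1]{h2014}}]\label{thm:curves}
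Curves and currents satisfy the following inequalities.
\begin{itemize}
\item[(a)] (Union) If $\cC$ and $\cC'$ have no curve in common, then $I(\cC+\cC')\ge I(\cC)+I(\cC')$.
\item[(b)] (Adjunction) A curve from $\alpha$ to $\beta$ with $s_+$ positive and $s_-$ negative ends satisfies
\[Q(\alpha)-Q(\beta)\ge s_++s_--2-w_++w_-.\]
\item[(c)] (Positive Ends) If the $\zeta_i$ come from positive ends of a curve at $\gamma^{q_i}$, and $p_i=\lfloor q_i\rho(\gamma)\rfloor$, then
\[w(\zeta_i)\le(q_i-1)p_i\qquad\text{and}\qquad\ell(\zeta_i,\zeta_j)\le\max(q_ip_j,q_jp_i).\]
\item[(d)] (Negative Ends) If the $\zeta_i$ come from negative ends of a curve at $\gamma^{q_i}$, and $p_i=\lceil q_i\rho(\gamma)\rceil$, then
\[w(\zeta_i)\ge(q_i-1)p_i\qquad\text{and}\qquad\ell(\zeta_i,\zeta_j)\ge\min(q_ip_j,q_jp_i).\]
\end{itemize}
\end{thm}

Here (b) is the relative adjunction formula, with the non-negative contributions of the genus and the singularities discarded.

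\subsection{Nearly Round Ellipsoids}\label{subsec:ellipsoids}
Fix an even integer $d\ge2$, an integer $K\ge2d$ and an irrational number $b$ with
\begin{equation}\label{eq:b}
1<b<1+\frac1{2K}.
\end{equation}
Let $\lambda_b$ be the contact form on $Y$ determined by the ellipsoid $\pi|z_1|^2+\pi|z_2|^2/b\le1$. It has two simple orbits $e_1$ and $e_2$, of action $1/2$ and $b/2$. Both are non-contractible, and
\[\rho(e_1)=\frac{1+b^{-1}}2\in\Big(1-\frac1{4K},1\Big)\qquad\text{and}\qquad\rho(e_2)=\frac{1+b}2\in\Big(1,1+\frac1{4K}\Big).\]
Their preimages are Hopf fibers, so
\begin{equation}\label{eq:Qe}
Q(e_1^ie_2^j)=-\tfrac12(i-j)^2=\tfrac12(i+j)^2-i^2-j^2.
\end{equation}
We call $D(\beta)=i+j$ the \emph{total multiplicity} of $\beta=e_1^ie_2^j$. It is even exactly when $\beta$ is null-homologous.

\begin{lemma}\label{lem:ellipsoid}
If $\beta=e_1^ie_2^j$ has $D(\beta)\le K$, then
\begin{equation}\label{eq:Ie}
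I(\beta)=\tfrac12D(\beta)^2+2j.
\end{equation}
The differential for $\lambda_b$ vanishes, and $e_1^d$ is the only generator of degree $d^2/2$. Finally, if $\beta$ is null-homologous and $I(\beta)\ge d^2/2$, then $D(\beta)\ge d$.
\end{lemma}

\begin{proof}
For $k\le K$ we have $\CZ(e_1^k)=2k-1$ and $\CZ(e_2^k)=2k+1$. With \eqref{eq:Qe}, this gives \eqref{eq:Ie}. All Conley--Zehnder indices are odd, so all generators have even degree and the differential vanishes.

By \eqref{eq:Ie}, the generators of total multiplicity $D\le K$ have distinct degrees, and these lie in the interval $[D^2/2,(D+2)^2/2)$. This proves the last claim. It remains to consider $D>K$. For all $k$, we have $\CZ(e_1^k)\ge2k\rho(e_1)-1$ and $\CZ(e_2^k)\ge2k+1$. Therefore
\[I(\beta)\ge\tfrac12D^2-(1-\rho(e_1))\cdot i(i+1)\ge\tfrac14D^2>d^2.\qedhere\]
\end{proof}

In particular, $\ECH_{d^2/2}(Y)$ has a unique non-zero element. We denote it by $\sigma_d$.

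We also need to sharpen Theorem \ref{thm:curves}(d) for ends at covers of $e_1$.

\begin{lemma}\label{lem:negative}
Let $\lambda_-$ be a constant multiple of $\lambda_b$. If a curve has $s_-$ negative ends, forming the orbit set $e_1^ie_2^j$ with $i+j\le K$, then
\[w_-\ge i^2+j^2-s_-.\]
\end{lemma}

\begin{proof}
For $q\le K$ we have $\lceil q\rho(e_1)\rceil=q$ and $\lceil q\rho(e_2)\rceil=q+1$. By Theorem \ref{thm:curves}(d), two ends of multiplicities $q$ and $q'$ at the same simple orbit have linking number at least $qq'$. So it suffices to show that an end of multiplicity $q$ has writhe at least $q^2-1$. For $e_2$, this is again Theorem \ref{thm:curves}(d).

Consider an end at $e_1^q$. It is the graph of a section $U(s,t)$ of $\xi$, where $s\ll0$ and $t\in\R/q\Z$. The curve is somewhere injective, so Siefring's asymptotic formula \cite{s2008} gives, for $0<l<q$,
\begin{equation}\label{eq:siefring}
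U(s,t+l)-U(s,t)=e^{\kappa_ls}\big(\phi_l(t)+o(1)\big)\qquad\text{as }s\to-\infty.
\end{equation}
Here $\kappa_l>0$, and $\phi_l$ is a nowhere vanishing eigenfunction of the asymptotic operator of $e_1^q$. The writhe of the end is the sum of the winding numbers of $\phi_1,\dots,\phi_{q-1}$.

By \cite[\S3]{hwz1995}, each $\phi_l$ has winding number at least $\lceil q\rho(e_1)\rceil=q$, and the eigenfunctions with any given winding number span a two-dimensional space. So those with winding number $q$ are pulled back from eigenfunctions on $e_1$ with winding number $1$, and they have period $1$ in $t$. But $\phi_l$ cannot have period $1$. If it did, we could add up \eqref{eq:siefring} at the points $t,t+l,\dots,t+(q-1)l$ and obtain $0=q\phi_l(t)+o(1)$. So each $\phi_l$ has winding number at least $q+1$, and the writhe is at least $(q-1)(q+1)$.
\end{proof}

\section{Systolic Bound For Dynamically Convex Domains}\label{sec:bound}

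In this section, we prove Theorem \ref{thm:weighted}. Let $X$ be as in that theorem, and let $\lambda$ be the corresponding contact form on $Y$. It is non-degenerate.

Dynamical convexity says that the contractible orbits of $\lambda$ have $\rho>1$. Passing to double covers, we see that all orbits have $\rho>1/2$. It follows that an orbit $\gamma$ of $\lambda$ with $\rho(\gamma)<1$ is simple, non-contractible and elliptic. Its preimage $\tilde\gamma$ is a symmetric orbit with $\rho(\tilde\gamma)<2$.

\subsection{Raising Rotation Numbers}\label{subsec:twist}
We begin by pushing the rotation numbers of these orbits up to nearly $1$. The new contact form is close to $\lambda$ in the $C^0$ topology, although not in the $C^2$ topology.

\begin{lemma}[Twisting]\label{lem:twist}
Let $L>0$ be a number that is not a period of $\lambda$, let $K\ge2$ and let $\epsilon>0$. Then there is a non-degenerate contact form $\lambda_+$ with $e^{-\epsilon}\lambda\le\lambda_+\le e^\epsilon\lambda$ and the following property. If $\gamma$ is a closed orbit of $\lambda_+$ with $\A(\gamma)<L$ and $\rho(\gamma)<1$, then
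\begin{itemize}
\item[(a)] $\gamma$ is simple and $\rho(\gamma)>1-1/K$,
\item[(b)] $\gamma$ is transversely isotopic to an orbit $\gamma'$ of $\lambda$ with $\rho(\gamma')<1$ and $\A(\gamma)\ge e^{-\epsilon}\A(\gamma')$.
\end{itemize}
\end{lemma}

\begin{proof}
We regard contact forms for $\xi$ as hypersurfaces in the symplectization, transverse to the Liouville vector field. The form $\lambda$ has finitely many orbits of action at most $L$. We modify it near each such orbit $\gamma'$ with $\theta:=\rho(\gamma')<1$, in disjoint tubes that avoid the other simple orbits of action at most $L$.

Since $\gamma'$ is elliptic, there is a trivialization of $\xi|_{\gamma'}$, homotopic to $\tau$, in which the linearized flow is a rigid rotation. The isotropic neighborhood theorem then gives coordinates $(s,t,z)\in\R\times\R/\Z\times\C$ near $\gamma'$ in which the symplectic form is $ds\wedge dt+dx\wedge dy$ and the hypersurface is
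\[s=-G_t(z)\qquad\text{where}\qquad G_t(z)=\theta\pi|z|^2+O(|z|^3).\]
Its characteristics are the graphs of the trajectories of the Hamiltonian $G_t$. We change $G_t$ in two steps.

First, we cut off the remainder $O(|z|^3)$ at a small scale $\delta$, so that $G_t=\theta\pi|z|^2$ near $z=0$. This changes the hypersurface by $O(\delta)$ in the $C^2$ norm. Every orbit of action at most $L$ survives, with the same action and linearized flow. These orbits are non-degenerate, so there are no new orbits of action at most $L$ when $\delta$ is small.

Second, choose $\theta'$ with $\max(\theta,1-1/K)<\theta'<1$. On a much smaller disk $\pi|z|^2\le\mu_0$, we replace $G_t$ by $g(\pi|z|^2)$, where
\[g'(0)=\theta',\qquad\theta\le g'\le\theta',\qquad g(\mu)=\theta\mu\quad\text{for $\mu$ near $\mu_0$}.\]
As $\mu_0\to0$, this change tends to zero in the $C^1$ norm. So for small $\delta$ and $\mu_0$, the new hypersurface defines a contact form $\lambda'$ with $e^{-\epsilon}\lambda<\lambda'<e^\epsilon\lambda$. The solid torus $\pi|z|^2\le\mu_0$ is invariant. Its core is a simple orbit with rotation number $\theta'$, and it is as close to $\gamma'$ as we like, in the $C^1$ topology and in action. Any other closed orbit in the solid torus winds $k\ge2$ times around it, since $g'$ takes no integer values. Such an orbit has rotation number $kg'(\pi|z|^2)>1$.

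So an orbit of $\lambda'$ with $\A\le L$ and $\rho\le1$ is either one of the cores, covered once, or a hyperbolic orbit of $\lambda$ with $\rho=1$. Now take non-degenerate forms converging to $\lambda'$ in $C^\infty$. Any sequence of their orbits with $\A<L$ and $\rho<1$ has a subsequence converging to such an orbit of $\lambda'$. The limit is not hyperbolic, since in that case the rotation numbers would eventually equal $1$. Hence it is a core, and (a) and (b) eventually hold. We take $\lambda_+$ far enough along the sequence of forms.
\end{proof}

\subsection{Index Of Multiple Covers}\label{subsec:excess}
We next estimate the ECH index of a multiple of a curve. The following inequality is the combinatorial part of the writhe bound in \cite{h2009}. We include a proof because we will apply it to a list of multiplicities that does not come from a somewhere injective curve.

\begin{lemma}\label{lem:lattice}
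Let $\gamma$ be a simple orbit of a non-degenerate form. Let $q_1,\dots,q_s$ be positive integers with sum $n$, and let $p_i=\lfloor q_i\rho(\gamma)\rfloor$. Then
\[\sum_{k=1}^n\CZ(\gamma^k)\ \ge\ \sum_{i,j}\max(q_ip_j,q_jp_i)+\sum_i\lceil q_i\rho(\gamma)\rceil.\]
\end{lemma}

\begin{proof}
Let $h:[0,n]\to\R$ be the function with $h(0)=0$ whose graph consists of the edges $(q_i,p_i)$ in order of decreasing slope. Then
\[\sum_{i,j}\max(q_ip_j,q_jp_i)=2\int_0^nh=2\sum_{k=1}^nh(k)-\sum_ip_i.\]
The reflection in the midpoint of an edge preserves that edge and the integer lattice. Therefore
\[2\sum_{k=1}^nh(k)=\sum_{k=1}^n\big(\lfloor h(k)\rfloor+\lceil h(k)\rceil\big).\]
Since $h(k)\le k\rho(\gamma)$, the $k$-th term on the right is at most $\CZ(\gamma^k)$ by \eqref{eq:cz}. Suppose that $k$ is the right endpoint of an edge with $p_i<q_i\rho(\gamma)$. Then $h(k)$ is an integer less than $k\rho(\gamma)$, and the $k$-th term is at most $\CZ(\gamma^k)-1$. The number of these edges is $\sum_i(\lceil q_i\rho(\gamma)\rceil-p_i)$, and the lemma follows.
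\end{proof}

Now let $\lambda_-<\lambda_+$ be non-degenerate forms, where $\lambda_-$ is a constant multiple of the form $\lambda_b$ in \S\ref{subsec:ellipsoids}.

\begin{definition}
Let $\cC$ be a current from $\alpha$ to $\beta$, and write $D(\cC)=D(\beta)$. The \emph{excess} of $\cC$ is
\[\ex(\cC):=I(\alpha)-\tfrac12D(\cC)^2.\]
\end{definition}

\begin{prop}[Excess Estimate]\label{prop:excess}
Let $\cC=\sum_am_aC_a$ be a current with $D(\cC)\le K$. Then
\begin{equation}\label{eq:superadditive}
\ex(\cC)\ge\sum_a\ex(m_aC_a).
\end{equation}
Moreover, let $C$ be a curve with $D(C)\le K$, whose positive ends are at closed orbits with rotation numbers $\rho_1,\dots,\rho_s$. Then for every $m\ge1$,
\begin{equation}\label{eq:excess}
\ex(mC)\ \ge\ m^2\Big(\sum_{i=1}^s\big(\lfloor\rho_i\rfloor+1\big)-2\Big)+m\sum_{i=1}^s\lceil\rho_i\rceil.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:Ie}, we have $\ex(\cC)=I(\cC)+2j$, where $j$ is the multiplicity of $e_2$ in the negative ends. The same formula holds for each $m_aC_a$, and $j$ is additive. So \eqref{eq:superadditive} follows from Theorem \ref{thm:curves}(a).

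Let $C$ run from $\alpha$ to $\beta$. Combining Theorem \ref{thm:curves}(b) with Lemma \ref{lem:negative} and \eqref{eq:Qe}, we find that the number of negative ends cancels and
\begin{equation}\label{eq:Qbound}
Q(\alpha)\ge\tfrac12D(C)^2+s-2-w_+.
\end{equation}
Consider the positive ends of $C$ at covers of one simple orbit $\gamma$. Let $q_i$ be their multiplicities, with sum $n$, and let $w_\gamma$ be the writhe of their braid. Theorem \ref{thm:curves}(c) gives
\[M:=\sum_{i,j}\max(q_ip_j,q_jp_i)\ \ge\ w_\gamma+\sum_i\lfloor q_i\rho(\gamma)\rfloor.\]
Apply Lemma \ref{lem:lattice} to the list in which each $q_i$ is repeated $m$ times. The double sum for this list is $m^2M$, so
\[\sum_{k=1}^{mn}\CZ(\gamma^k)\ \ge\ m^2\Big(w_\gamma+\sum_i\lfloor q_i\rho(\gamma)\rfloor\Big)+m\sum_i\lceil q_i\rho(\gamma)\rceil.\]
Sum this over $\gamma$ and add $m^2$ times \eqref{eq:Qbound}. The left side becomes $I(\alpha^m)$, the writhes cancel on the right side, and we obtain \eqref{eq:excess}.
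\end{proof}

\subsection{Proof Of Weighted Inequality}\label{subsec:weighted}
We can now bound the spectral invariants of $\lambda$ from below. Let
\[w:=\inf_{\gamma\in\mathcal P}\frac{\A(\gamma)}{\sqrt{\slk(\gamma)+2}},\]
with the convention that $w=\infty$ if $\mathcal P$ is empty.

\begin{prop}\label{prop:spectralbound}
The set $\mathcal P$ is non-empty, and $c_{\sigma_d}(\lambda)\ge dw/2$ for every even $d\ge2$.
\end{prop}

\begin{proof}
Fix $d$ and $0<\epsilon<1/2$. We choose the remaining data in the following order.
\begin{itemize}
\item A number $r>0$ such that $r\lambda_b<\frac12\lambda$ for all $b\in[1,2]$.
\item A number $L>2c_{\sigma_d}(\lambda)$ that is not a period of $\lambda$.
\item An integer $K\ge\max(2d,\,2L/r,\,2L/T_{\min})$, where $T_{\min}$ is the least period of $\lambda$.
\item An irrational $b$ satisfying \eqref{eq:b}, and a form $\lambda_+$ given by Lemma \ref{lem:twist}.
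\end{itemize}
Let $\lambda_-=r\lambda_b$. Then $\lambda_-<\lambda_+$, and $c_{\sigma_d}(\lambda_+)\le e^\epsilon c_{\sigma_d}(\lambda)<L$ by Theorem \ref{thm:spectral}(a).

Apply Lemma \ref{lem:existence} to the generator $e_1^d$. We obtain a current $\cC=\sum_am_aC_a$ from $\alpha$ to a null-homologous $\beta$ with
\[\A(\beta)\le\A(\alpha)\le c_{\sigma_d}(\lambda_+)<L\qquad\text{and}\qquad I(\alpha)\le d^2/2\le I(\beta).\]
The action bound gives $D(\cC)\le2L/r\le K$, and Lemma \ref{lem:ellipsoid} gives $D(\cC)\ge d$. Therefore
\begin{equation}\label{eq:nonpositive}
\sum_a\ex(m_aC_a)\le\ex(\cC)\le0.
\end{equation}

Every orbit of $\lambda_+$ with action less than $L$ has positive rotation number, by Lemma \ref{lem:twist}(a). Call $C_a$ \emph{special} if it has just one positive end and the orbit at that end has $\rho<1$. If $C_a$ is not special, then the coefficient of $m^2$ in \eqref{eq:excess} is non-negative, and so
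\begin{equation}\label{eq:ordinary}
\ex(m_aC_a)>0.
\end{equation}

Suppose that $C_a$ is special, with positive end at $\gamma_a$. Then $\gamma_a$ is simple. Let $\gamma_a'$ be the orbit of $\lambda$ provided by Lemma \ref{lem:twist}(b), and let $\tilde\gamma_a$ be the symmetric orbit on $\partial X$ lying over $\gamma_a'$. Since $m_a\A(\gamma_a)<L$ and $\A(\gamma_a)\ge T_{\min}/2$, we have $m_a\le K$. By Lemma \ref{lem:twist}(a), it follows that $\CZ(\gamma_a^k)=2k-1$ for $k\le m_a$. Using \eqref{eq:Qsl}, we can thus compute the excess exactly.
\[\ex(m_aC_a)=m_a^2\cdot\ex(C_a)\qquad\text{where}\qquad\ex(C_a)=\tfrac12\big(\slk(\tilde\gamma_a)+2-D(C_a)^2\big).\]
On the other hand, \eqref{eq:excess} with $m=1$ gives $\ex(C_a)\ge0$. Hence
\begin{equation}\label{eq:special}
\ex(m_aC_a)\ge0\qquad\text{and}\qquad D(C_a)^2\le\slk(\tilde\gamma_a)+2.
\end{equation}

Comparing \eqref{eq:nonpositive}, \eqref{eq:ordinary} and \eqref{eq:special}, we conclude that every $C_a$ is special. There is at least one, since $D(\cC)\ge d$. Self-linking numbers are odd, so \eqref{eq:special} shows that $\tilde\gamma_a\in\mathcal P$ and that
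\[\A(\gamma_a)\ge\tfrac12e^{-\epsilon}\A(\tilde\gamma_a)\ge\tfrac12e^{-\epsilon}w\cdot D(C_a).\]
Summing over the components with their multiplicities, we find that
\[e^\epsilon c_{\sigma_d}(\lambda)\ge\A(\alpha)\ge\tfrac12e^{-\epsilon}w\cdot D(\cC)\ge\tfrac12e^{-\epsilon}wd.\]
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
The class $\sigma_d$ has degree $d^2/2$. By \eqref{eq:volume}, Theorem \ref{thm:spectral}(b) and Proposition \ref{prop:spectralbound},
\[\vol(X)=\lim_{d\to\infty}\frac{c_{\sigma_d}(\lambda)^2}{d^2/2}\ge\frac{w^2}2.\qedhere\]
\end{proof}

\section{Convexity Versus Dynamical Convexity}\label{sec:final}

In this section, we prove Viterbo's inequality for symmetric convex bodies, and we show that it does not extend to symmetric, dynamically convex domains.

\subsection{Proof Of Main Theorem}\label{subsec:mainproof}
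The inequality is a combination of Theorems \ref{thm:unknot} and \ref{thm:weighted}. For the equality case, we use a standard perturbation argument (compare \cite{apb2014}).

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every symmetric convex body is a Hausdorff limit of symmetric convex bodies with smooth, positively curved boundary. Positive curvature is a $C^2$-open condition, and non-degenerate contact forms on $Y$ are $C^\infty$-dense. Since $c$ and $\vol$ are continuous on convex bodies, we may assume that $\partial X$ is smooth and positively curved, and that its closed orbits are non-degenerate.

Then $X$ is dynamically convex \cite{hwz1998}, so Theorem \ref{thm:weighted} applies. Every $\gamma\in\mathcal P$ is unknotted by Theorem \ref{thm:unknot}, and so $\slk(\gamma)=-1$ by Bennequin's inequality. Thus
\[c(X)^2\le\inf_{\gamma\in\mathcal P}\A(\gamma)^2\le2\vol(X).\]

Now let $X$ be any symmetric convex body with smooth, positively curved boundary for which equality holds. Let $S\subset\partial X$ be the union of the closed orbits of period $c(X)$. It is closed and symmetric. Suppose that $S\ne\partial X$, and choose a non-zero, even, smooth function $h\ge0$ whose support is disjoint from $S$. For small $t>0$, the contact form $(1-th)\lambda_0|_{\partial X}$ corresponds to a symmetric convex body $X_t$ with $\vol(X_t)<\vol(X)$. By the inequality just proved, $\partial X_t$ has a closed orbit of period less than $c(X)$, and this orbit must meet the support of $h$. As $t\to0$, a subsequence of these orbits converges to a closed orbit on $\partial X$ that has period at most $c(X)$ and meets the support of $h$. This contradicts the choice of $h$.

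So every orbit on $\partial X$ is closed with least period $c(X)$. A star-shaped domain in $\C^2$ with this property is symplectomorphic to a ball, by \cite[Prop.~4.3]{abhs1}. Conversely, equality holds for balls and both sides are symplectic invariants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
The body $X'=\frac12(X-X)$ is symmetric. We have $c(-X)=c(X)$, so the Brunn--Minkowski inequality for $\sqrt c$ in \cite{ao2008} gives $c(X)\le c(X')$. The Rogers--Shephard inequality \cite{rs1957} gives $\vol(X')\le2^{-4}\binom84\vol(X)=\frac{35}8\vol(X)$. Now apply Theorem \ref{thm:main} to $X'$.
\end{proof}

\subsection{Counter-Examples}\label{subsec:example}
By Theorem \ref{thm:weighted}, the way to violate \eqref{eq:viterbo} with a symmetric, dynamically convex domain is to create a knotted symmetric orbit with small rotation number. Following the method of \cite{abhs2}, we do this by inserting a negative twist into a periodic flow.

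\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $E$ be the ellipsoid $\pi|z_1|^2/3+\pi|z_2|^2/5\le1$, which has $2\vol(E)=15$. The orbits on the two axes have periods $3$ and $5$, and rotation numbers $8/5$ and $8/3$. Every other orbit is a $(3,5)$ torus knot with period $15$ and rotation number $8$. The antipodal map is the flow at time $15/2$.

These other orbits are parametrized by an open annulus of symplectic area $1$. Choose a closed disk of area $A<1$ in this annulus. The solid torus over it has coordinates $t,\varphi\in\R/\Z$ and $\mu\in[0,A]$, with $(\mu,\varphi)$ symplectic polar coordinates on the disk, in which
\[\lambda_0=15\,dt+\mu\,d\varphi.\]
The antipodal map is $t\mapsto t+1/2$. Fix $0<\kappa<7$ and a smooth function $g(\mu)$ that vanishes near $A$ and satisfies $-\kappa\le g'\le0$. On the solid torus, we replace $\lambda_0$ by the antipodally invariant form
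\[\lambda_g:=(15-g(\mu))\,dt+\mu\,d\varphi.\]
Since $0\le g(\mu)\le\kappa(A-\mu)$, we have
\[\lambda_g\wedge d\lambda_g=T(\mu)\,dt\wedge d\mu\wedge d\varphi\qquad\text{where}\qquad T:=15-g+\mu g'\ge15-\kappa A>8.\]
The same bound holds for $sg$ with $0\le s\le1$. By Gray's theorem on the quotient, $\lambda_g$ is therefore equivariantly diffeomorphic to the contact form of a symmetric star-shaped domain $X$.

In the solid torus, the Reeb vector field is $T^{-1}(\partial_t+g'\partial_\varphi)$. A closed orbit that winds $k$ times in the $t$ direction has period $kT(\mu)>8$ and rotation number
\[k\cdot(8+g'(\mu))\ge8-\kappa>1.\]
The orbits outside the solid torus are unchanged. So $X$ is dynamically convex and $c(X)=3$. Finally, integration by parts gives
\[2\vol(X)=15(1-A)+\int_0^AT\,d\mu=15-2\int_0^Ag\,d\mu.\]
This tends to $8$ as $A\to1$, $\kappa\to7$ and $g$ approaches $\kappa(A-\mu)$. Hence $c(X)^2/2\vol(X)$ tends to $9/8$.
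\end{proof}

\end{document}
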